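\documentclass[11pt,fleqn]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\Ca}{\mathcal C}
\newcommand{\db}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Intersections of spectral sets and the subadditivity of analytic capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that analytic capacity satisfies
$\gamma(E\cup F)+\gamma(E\cap F)\le\gamma(E)+\gamma(F)$ for all compact
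plane sets $E$ and $F$. This solves the subadditivity problem for analytic
capacity. We deduce that the intersection of $n$ arbitrary spectral sets of a
$2\times2$ matrix is a complete $\cot(\pi/4n)$-spectral set, and that this
constant is optimal.
\end{abstract}

\section{Introduction and the main results.}

For a closed subset $X$ of the Riemann sphere $\Ch$, we write $R(X)$ for the
rational functions with no pole in $X$, and $\|f\|_X=\sup_X|f|$. For a compact
set $E\subset\Ch$, we write $\mathcal B(E)$ for the holomorphic functions on
$\Ch\setminus E$ of modulus at most one.

\subsection{Spectral sets and their intersections.}
Let $A$ be a bounded Hilbert space operator with spectrum in $X$. One calls $X$
a \emph{$K$-spectral} set for $A$ if $\|f(A)\|\le K\|f\|_X$ on $R(X)$, and a
\emph{spectral} set if this holds with $K=1$. The word \emph{complete} is added
when the inequality holds for matrix-valued rational functions of every size;
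see \cite{paul}.

Badea, Beckermann and Crouzeix \cite{bbc} proved that two spectral disks of the
sphere always intersect in a complete $(2+2/\sqrt3)$-spectral set, and they
obtained the constant $n+n(n-1)/\sqrt3$ for $n$ disks in \cite{bbc2}. The best
constant for two disks is now known to be $2$. The lower bound is due to
Tsikalas \cite{ts}, the scalar upper bound to Jin \cite{jin} and, for the
annulus, also to Lorist and Schwenninger \cite{ls}, and the complete bound to
Putinar and Tsikalas \cite{pt}. The problem of intersecting general
$K$-spectral sets is raised in \cite{bbc2}. Positive results, with constants
depending on the geometry, are given in \cite{dopa} for disjoint boundaries and
in \cite{dey} for transversal ones.

\subsection{The Carath\'eodory metric and analytic capacity.}
The lower bound in \cite{bbc} comes from a Jordan block of order two and from
the infinitesimal Carath\'eodory metric of the annulus. For the complement of a
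compact set $E$, this metric is
\[
 c(E,a)=\sup\{|f'(a)| : f\in\mathcal B(E)\},\qquad a\in\C\setminus E .
\]
Placing the base point at infinity gives the \emph{analytic capacity} of a
compact set $E\subset\C$,
\[
 \gamma(E)=\sup\{|f'(\infty)| : f\in\mathcal B(E)\},\qquad
 f'(\infty)=\lim_{z\to\infty}z\,(f(z)-f(\infty)).
\]
Thus $c(E,a)$ is the analytic capacity of the image of $E$ under
$z\mapsto1/(z-a)$. In both suprema one may require that $f$ vanish at the base
point. By Montel's theorem both are attained, and both are continuous along
decreasing sequences of compact sets.

For general sets, the intersection problem is already difficult for the
smallest non-normal matrices. Consider the following two questions.

\begin{question}\label{q1}
Let $X_j$ be a $K_j$-spectral set for a $2\times2$ matrix, $1\le j\le n$. What
is the best constant for $X_1\cap\dots\cap X_n$ in terms of $K_1,\dots,K_n$?
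\end{question}

\begin{question}\label{q2}
Does $\gamma(E\cup F)\le\gamma(E)+\gamma(F)$ hold for all compact sets
$E,F\subset\C$?
\end{question}

For a Jordan block, Question~\ref{q1} asks for the best bound on the analytic
capacity of a union (Lemma~\ref{lem:two} below). Question~\ref{q2} is the
\emph{subadditivity problem}, which originates in the work of Vitushkin
\cite{vit} on rational approximation; see also Davie \cite{davie}. The answer
is positive for subsets of a line (Pommerenke \cite{pom}) and for two disjoint
continua (Suita \cite{suita}). In his solution of Painlev\'e's problem, Tolsa
\cite{tolsa} proved the semiadditivity
$\gamma(E\cup F)\le C(\gamma(E)+\gamma(F))$, with an absolute constant $C$
coming from non-homogeneous Calder\'on--Zygmund theory. Younsi and Ransford
\cite{yr} gave numerical evidence for $C=1$. They also reduced
Question~\ref{q2} to finite unions of disjoint disks of equal radius, so that it
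is a question about finite intersections of disks of the Riemann sphere. We know
of no earlier proof that $C=1$.

\subsection{Statement of the results.}
Our main result answers Question~\ref{q2} in a stronger form.

\begin{theorem}\label{thm1}
For all compact sets $E,F\subset\C$,
\[
 \gamma(E\cup F)+\gamma(E\cap F)\le\gamma(E)+\gamma(F).
\]
Equivalently, $c(E\cup F,a)+c(E\cap F,a)\le c(E,a)+c(F,a)$ for all compact sets
$E,F\subset\Ch$ and all $a\in\C\setminus(E\cup F)$.
\end{theorem}

The proof does not use Tolsa's theorem, so it also gives a short new proof of
semiadditivity. Theorem~\ref{thm1} places analytic capacity within Choquet's
theory. As usual, the analytic capacity of an arbitrary set is the supremum of
the capacities of its compact subsets.

\begin{corollary}\label{cor1}
Every Borel set $E\subset\C$ is capacitable, that is,
$\gamma(E)=\inf\{\gamma(U): U\supset E,\ U\text{ open}\}$. The inequality of
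Theorem~\ref{thm1} holds for Borel sets, and
$\gamma(\bigcup_jE_j)\le\sum_j\gamma(E_j)$ for every sequence of Borel sets.
\end{corollary}

There is also a version with two base points. For distinct points
$a,b\in\Ch\setminus E$, define the angle $\theta=\theta(E,a,b)\in[0,\pi/2]$ by
either of the formulas
\begin{equation}\label{eq:theta}
\begin{split}
 \sin\theta&=\sup\{|f(a)| : f\in\mathcal B(E),\ f(b)=0\},\\
 \tan(\theta/2)&=\sup\{|f(a)| : f\in\mathcal B(E),\ f(b)=-f(a)\}.
\end{split}
\end{equation}
An automorphism of the unit disk shows that they agree. The number $\sin\theta$
is the pseudohyperbolic form of the Carath\'eodory distance between $a$ and $b$.

\begin{theorem}\label{thm2}
For compact sets $E,F\subset\Ch$ and distinct points $a,b\notin E\cup F$,
\[
 \theta(E\cup F,a,b)+\theta(E\cap F,a,b)\le\theta(E,a,b)+\theta(F,a,b).
\]
\end{theorem}

These two theorems settle Question~\ref{q1}.

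\begin{theorem}\label{thm3}
Let $A$ be a $2\times2$ matrix, and let the closed set $X_j\subset\Ch$ be
$K_j$-spectral for $A$, where $K_j\ge1$ and $1\le j\le n$. Then
$X_1\cap\dots\cap X_n$ is a complete $K$-spectral set for $A$, where $K$ is
defined by
\begin{equation}\label{eq:K}
 \sum_{j=1}^n\arctan\frac{K_j}{K}=\frac\pi4 .
\end{equation}
If $A$ has only one eigenvalue, $K$ may be replaced by the number
$K_1+\dots+K_n\le K$. Both constants are optimal for all $K_1,\dots,K_n$, even
for scalar functions.
\end{theorem}

For $n$ spectral sets we get $K=\cot(\pi/4n)$. In particular, the best constant
for two arbitrary spectral sets of a $2\times2$ matrix is $1+\sqrt2$, which
exceeds the constant $2$ for two disks. No regularity or connectivity of the
sets is assumed. We make no claim for larger matrices.

To prove Theorem~\ref{thm1} we replace a compact set by a smooth weight
$q\ge0$, and holomorphic functions by solutions of $\db u=-q\bar u$. These are
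generalized analytic functions in the sense of Vekua \cite{vekua}. The resulting
kernels imitate the Szeg\H o and Garabedian kernels, and our comparison with
$\gamma$ follows Garabedian's duality \cite{gar}. Melnikov's discrete approach
\cite{mel} is a related regularization. The main point is that the second
variation of the regularized capacity has a sign. We obtain it from a maximum
principle for a real primitive of $u^2-\sum_k u_k^2$, where $u=\sum_ku_k$ is a
sum of solutions. Primitives of squares are a basic tool in Smirnov's work on the
Ising model \cite{smirnov}. The analogy with the energy density of that model
\cite{hs} suggested the argument, but no result about it is used.

In \S2 we deduce Theorems~\ref{thm2} and~\ref{thm3} from Theorem~\ref{thm1}. The
sign of the second variation comes from a three-point inequality proved in \S3.
Theorem~\ref{thm1} and Corollary~\ref{cor1} are proved in \S4. Sections 3 and 4
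do not depend on \S2.

Throughout, $m$ is area measure divided by $\pi$, and
\[
 \Ca g(z)=\int\frac{g(\zeta)}{z-\zeta}\,dm(\zeta)
\]
is the Cauchy transform, so that $\db\,\Ca g=g$ in the sense of distributions.

\section{Proof of Theorems \ref{thm2} and \ref{thm3} using Theorem \ref{thm1}}

We first show that $\theta$ is the analytic capacity per period of a periodic
set.

\begin{lemma}\label{lem:period}
Let $E\subset\C\setminus\{0\}$ be compact, and put
$\widetilde E=\{z\in\C: e^{iz}\in E\}$ and
$E_N=\{z\in\widetilde E: 0\le\Re z\le2\pi N\}$. Then
$\gamma(E_N)/N\to\theta(E,0,\infty)$ as the integer $N$ tends to infinity.
\end{lemma}

\begin{proof}
We may assume $E\neq\emptyset$. Write $\gamma_N=\gamma(E_N)$,
$\theta=\theta(E,0,\infty)$ and $z=x+iy$, and fix $M$ with
$\widetilde E\subset\{|y|<M\}$. The function $\tanh$ maps the strip
$|\Im w|<\pi/4$ conformally onto the unit disk. Hence $\gamma_N$ is the maximum
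of $|G'(\infty)|$ over the functions $G$ holomorphic off $E_N$ with
$G(\infty)=0$ and $|\Im G|\le\pi/4$.

\emph{Upper bound.} Take such a function with $G(z)=-\gamma_N/z+O(z^{-2})$.
For large $N$ we have $E_N\subset\{|z|<7N\}$, so Schwarz's lemma gives
$G=O(1)$ on $|z|\ge14N$. Also $G'(z)=O(1/\operatorname{dist}(z,E_N))$, since
$\Im G$ is bounded. Therefore $G=O(\log N)$ on the vertical sides of the
rectangle $[-1,2\pi N+1]\times[-M,M]$. Integration around this rectangle gives
\begin{equation}\label{eq:jump}
 \frac1{2\pi N}\int_0^{2\pi N}\Im\big(G(x+iM)-G(x-iM)\big)\,dx
 =\frac{\gamma_N}N+o(1).
\end{equation}
In particular $\ell:=\limsup\gamma_N/N\le\pi/2$. If $E$ separates $0$ from
$\infty$, then $\theta=\pi/2\ge\ell$.

Otherwise $0$ and $\infty$ lie in one component $\Omega$ of $\Ch\setminus E$.
The set $\widetilde\Omega=\{z:e^{iz}\in\Omega\}$ is connected, because $\Omega$
contains a circle around $0$. On $\widetilde\Omega$ the functions
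\[
 g_N(z)=\frac1N\sum_{k=0}^{N-1}\big(G(z+2\pi k)-\Re G(iM+2\pi k)\big)
\]
form a normal family. Let $g$ be a limit along a subsequence on which
$\gamma_N/N\to\ell$. Then $|\Im g|\le\pi/4$, and $g(z+2\pi)-g(z)$ is real, hence
constant. This constant is zero because $g'(z)=O(1/y)$ as $y\to+\infty$. So
$g(z)=h(e^{iz})$, where $h$ is holomorphic on $\Omega$: the singularities at $0$
and $\infty$ are removable since $\Im h$ is bounded. By \eqref{eq:jump} and the
mean value property, $\Im(h(0)-h(\infty))=\ell$. For $w,w'$ in the strip, the
pseudohyperbolic distance between $\tanh w$ and $\tanh w'$ is
\[
 \Big|\frac{\sinh(w-w')}{\cosh(w-\overline{w'})}\Big|\ge|\sin\Im(w-w')| .
\]
It follows that $\ell\le\theta$.

\emph{Lower bound.} Let $0<\psi<\theta$. By \eqref{eq:theta} there is a bounded
function $h$, holomorphic off $E$, with $|\Im h|\le\pi/4$ and
$h(0)=-h(\infty)=i\psi/2$. Put $g(z)=h(e^{iz})$ off $\widetilde E$, and $g=0$ on
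$\widetilde E$. Then
\[
 r:=g-\tfrac{i\psi}2\sgn y=O(e^{-|y|}).
\]
Choose a smooth function $\chi=\chi(x)$ with values in $[0,1]$, supported in
$[0,2\pi N]$, equal to $1$ on $[\sqrt N,2\pi N-\sqrt N]$, and satisfying
$|\chi'|\le2/\sqrt N$. Define
\[
 G(z)=\chi(x)\,r(z)-\Ca(r\,\db\chi)(z)
 +\frac\psi{2\pi}\int_\R\frac{\chi(t)}{t-z}\,dt .
\]
In the sense of distributions $\db G=\chi\,\db g$, so $G$ agrees almost
everywhere with a function holomorphic off $E_N$. This function is bounded near
infinity. Letting $z\to-\infty$ along the real axis, we find $G(\infty)=0$ and
$G'(\infty)=-\psi N+O(\sqrt N)$.

The middle term of $G$ is $O(N^{-1/2}\log N)$, uniformly in $z$. Thus, with
$P_y$ the Poisson kernel of the half-plane,
\[
 \Im G=\chi\Im r+\tfrac\psi2(\sgn y)\,P_{|y|}*\chi+o(1).
\]
For $|y|\le N^{1/4}$ we have $P_{|y|}*\chi=\chi+o(1)$, so
$\Im G=\chi\Im g+o(1)$. For $|y|>N^{1/4}$ we have $r=o(1)$, so
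$|\Im G|\le\psi/2+o(1)$. In both regions $|\Im G|\le\pi/4+o(1)$ uniformly.
Hence $\liminf\gamma_N/N\ge\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
After a M\"obius transformation, $a=0$ and $b=\infty$. The operation
$E\mapsto E_N$ preserves unions and intersections. Apply Theorem~\ref{thm1} to
$E_N$ and $F_N$, divide by $N$, and use Lemma~\ref{lem:period}.
\end{proof}

We turn to matrices. Up to unitary equivalence, a non-scalar $2\times2$ matrix
has one of the two forms
\begin{equation}\label{eq:forms}
 A=\begin{pmatrix}a&t\\0&a\end{pmatrix},\qquad
 A=\frac{a+b}2\,I+\frac{a-b}2\,J_\kappa,\quad
 J_\kappa=\begin{pmatrix}0&\kappa^{-1}\\ \kappa&0\end{pmatrix},
\end{equation}
with $t>0$, $a\ne b$ and $0<\kappa\le1$. For a closed set $X$ containing the
eigenvalues, let $c_X$ and $\theta_X$ be the suprema of $c(E,a)$ and
$\theta(E,a,b)$ over the compact sets $E\subset\Ch\setminus X$. By Runge's
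theorem, the same numbers result from using the unit ball of $R(X)$ instead of
$\mathcal B(E)$ in the definitions of $c$ and $\theta$. The next lemma is
essentially known (compare \cite{fr} and \cite[\S4]{bbc}).

\begin{lemma}\label{lem:two}
For the two matrices in \eqref{eq:forms}, the least $K$ for which $X$ is
$K$-spectral equals, respectively,
\[
 \max(1,\,t\,c_X)\qquad\text{and}\qquad
 \max\big(1,\,\kappa^{-1}\tan(\theta_X/2)\big).
\]
The least complete constant is the same.
\end{lemma}

\begin{proof}
Call the stated value $K_0$. It is a lower bound. Indeed, we may take $f=1$; in
the first case $tf'(a)$ is an entry of $f(A)$; and in the second case
$f(A)=f(a)J_\kappa$ whenever $f(b)=-f(a)$.

Conversely, suppose $K_0<\infty$. A diagonal similarity of condition number
$K_0$ changes $t$ into $t/K_0$, or $\kappa$ into $K_0\kappa\le1$. It therefore
suffices to show that $X$ is a complete spectral set when $K_0=1$.

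Let $F$ be a matrix-valued rational function with $\|F\|_X<1$, and put $b=a$ in
the first case. For $\|Z\|<1$, the map
\[
 W\mapsto(I-ZZ^*)^{-1/2}(W-Z)(I-Z^*W)^{-1}(I-Z^*Z)^{1/2}
\]
is a bijection of the closed unit ball of matrices. Using it with $Z=F(b)$ and
with $Z=F(b)\otimes I$, we reduce to $F(b)=0$ and $\|F\|_X\le1$. In the first
case we then have $\|F(A)\|=t\|F'(a)\|\le t\,c_X\le1$. In the second case
$F(A)=F(a)\otimes\frac12(I+J_\kappa)$, and
\[
 \|F(A)\|\le\sin\theta_X\cdot\frac{1+\kappa^2}{2\kappa}\le1,
\]
because $\tan(\theta_X/2)\le\kappa\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Put $X=\bigcap_jX_j$. A compact subset of $\Ch\setminus X$ is a union of compact
sets $E_j\subset\Ch\setminus X_j$. Theorems~\ref{thm1} and~\ref{thm2} therefore
give
\begin{equation}\label{eq:sub}
 c_X\le\sum_jc_{X_j},\qquad \theta_X\le\sum_j\theta_{X_j}.
\end{equation}
Let $\Phi(x)=\tan\sum_j\arctan(K_jx)$ for $0<x\le1/K$. By induction on the number
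of terms, the addition formula for the tangent shows that $\Phi(x)/x$ is
nondecreasing. Hence
\begin{equation}\label{eq:Phi}
 K_1+\dots+K_n\le\Phi(x)/x\le K .
\end{equation}
Scalar matrices are trivial, so two cases remain.

\begin{description}
\item[Case 1:] $A$ has the first form in \eqref{eq:forms}. By
Lemma~\ref{lem:two}, $t\,c_{X_j}\le K_j$. So $t\,c_X\le\sum_jK_j$ by
\eqref{eq:sub}, and the same lemma gives the assertion.

For optimality take $a=0$, $t=(1-\varepsilon)/\varepsilon$, distinct unimodular
numbers $\omega_j$, and the disks $X_j=\{z:|z-\omega_j|\ge\varepsilon K_j\}$ of
the sphere. Here $c_{X_j}=\varepsilon K_j/(1-\varepsilon^2K_j^2)$, so $X_j$ is
$K_j$-spectral for small $\varepsilon$. The function
$f(z)=\sum_j\varepsilon K_j\omega_j^2/(\omega_j-z)$ satisfies
$\|f\|_X\le1+O(\varepsilon)$ and $tf'(0)=(1-\varepsilon)\sum_jK_j$.

\item[Case 2:] $A$ has the second form. We need
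$\tan(\theta_X/2)\le K\kappa$, which is clear if $\kappa\ge1/K$. If $\kappa<1/K$,
Lemma~\ref{lem:two} gives $\theta_{X_j}/2\le\arctan(K_j\kappa)$. Then
$\tan(\theta_X/2)\le\Phi(\kappa)\le K\kappa$ by \eqref{eq:sub} and
\eqref{eq:Phi}.

For optimality we may assume $K>1$. We describe the sets in a M\"obius
coordinate in which $a$ and $b$ become $0$ and $\infty$. Put
$\theta_j=2\arctan(K_j/K)$. By \eqref{eq:K}, the unit circle is a union of closed
arcs $I_j$ of length $4\theta_j$. Since $I_j$ has logarithmic capacity
$\sin\theta_j$, the Green function of its complement with pole at $\infty$ takes
the value $-\log\sin\theta_j$ at $0$. The Riemann map then shows that
$\theta(I_j,0,\infty)=\theta_j$; for $n=1$ this is obvious.

Fix $\kappa\in(1/K,1]$, so that $\tan(\theta_j/2)<K_j\kappa$. By Montel's theorem
and Lemma~\ref{lem:two}, the complement $X_j$ of a sufficiently small open
neighborhood of $I_j$ is $K_j$-spectral for $A$. The intersection $X$ misses the
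unit circle, so $\theta_X=\pi/2$ and the best constant for $X$ is $1/\kappa$. This
is as close to $K$ as we wish.\qedhere
\end{description}
\end{proof}

\section{A three-point inequality for perturbed Cauchy kernels}

A \emph{weight} will mean a nonnegative function $q\in C_c^\infty(\C)$. We need
three standard properties of the Cauchy transform on a bounded disk $B$. It is
compact on $L^{3/2}(B)$, bounded from $L^{3/2}(B)$ to $L^3(B)$ (Young's
inequality), and bounded from $L^3(B)$ to $L^\infty(B)$ (H\"older's inequality).

We also use Stokes' theorem in the following form. Let $F$ be smooth outside
finitely many points $z_k$, with $F=O(|z|^{-2})$ at infinity and
$(z-z_k)F(z)\to\rho_k$ as $z\to z_k$. If the pointwise derivative $\db F$ is
integrable, then
\begin{equation}\label{eq:res}
 \sum_k\rho_k=-\int\db F\,dm .
\end{equation}

\begin{lemma}\label{lem:exist}
Let $q$ be a weight and let $w,a\in\C$. The equation
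\begin{equation}\label{eq:u}
 u+\Ca(q\bar u)=\frac a{z-w}
\end{equation}
has a unique solution $u\in L^{3/2}_{\rm loc}(\C)$. Away from $w$ it is smooth and
satisfies $\db u=-q\bar u$. Moreover, $u=O(1/|z|)$ at infinity, and
\begin{equation}\label{eq:pole}
 u(z)=\frac a{z-w}+O\Big(\log\frac1{|z-w|}\Big)\qquad(z\to w).
\end{equation}
If $q$ runs through a line segment of weights, then $u-a/(z-w)$ varies
continuously in $L^3_{\rm loc}(\C)$.
\end{lemma}

\begin{proof}
Let $B$ be any disk containing $w$ and $\supp q$. The map
$u\mapsto\Ca(q\bar u)$ is a compact operator on $L^{3/2}(B)$, regarded as a real
Banach space. A solution on $B$ extends to $\C$ by the equation itself, and it is
$O(1/|z|)$ at infinity.

If $a=0$, then $\db u=-q\bar u$ on $\C$, and $u$ is smooth by elliptic
regularity. Formula \eqref{eq:res} for $u^2$ gives $\int q|u|^2dm=0$, whence
$u=-\Ca(q\bar u)=0$. The Fredholm alternative now yields existence and uniqueness
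for every $a$. Smoothness away from $w$ again follows from elliptic regularity.

The function $v=u-a/(z-w)=-\Ca(q\bar u)$ lies in $L^3(B)$, and
\[
 v(z)=-\bar a\int\frac{q(\zeta)\,dm(\zeta)}{(z-\zeta)\,\overline{(\zeta-w)}}
      -\Ca(q\bar v)(z).
\]
The first term grows at most logarithmically at $w$ and the second is bounded.
This proves \eqref{eq:pole}. Along a segment of weights the invertible operator in
\eqref{eq:u} varies continuously in norm. So $u$ varies continuously in
$L^{3/2}(B)$, and $v=-\Ca(q\bar u)$ varies continuously in $L^3(B)$.
\end{proof}

The solution of \eqref{eq:u} depends real-linearly on $a$. For $z\ne w$ we can
therefore define two numbers $L(z,w)$, $S(z,w)$ and a real-linear map $T(z,w)$ of
$\C=\R^2$ by
\[
 u(z)=L(z,w)\,a+S(z,w)\,\bar a,\qquad T(z,w)\,a=\overline{u(z)} .
\]
Traces and determinants are always taken over $\R$. We put
\[
 D(z,w)=-\det T(z,w)=|L(z,w)|^2-|S(z,w)|^2,
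\]
and we add a subscript when the weight has to be specified. Recall that the
adjugate $M^\#$ of a real-linear map $M$ of $\C$ is its adjoint for the area form
$\omega(a,b)=\Im(\bar ab)$. It satisfies
\[
 MM^\#=M^\#M=(\det M)I,\qquad M+M^\#=(\tr M)I,\qquad (MN)^\#=N^\#M^\# .
\]

\begin{lemma}\label{lem:resolvent}
For weights $q,q'$ and $z\ne w$, we have $T_q(w,z)=T_q(z,w)^\#$ and
\begin{equation}\label{eq:resolvent}
 T_{q'}(z,w)-T_q(z,w)=-\int T_q(z,\zeta)\,T_{q'}(\zeta,w)\,(q'-q)(\zeta)\,dm(\zeta).
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ solve \eqref{eq:u} with weight $q'$, pole $w$ and residue $a$. Let $v$
solve it with weight $q$, pole $z$ and residue $b$. By \eqref{eq:res} for $uv$,
\[
 b\,u(z)+a\,v(w)=\int(q'\bar uv+qu\bar v)\,dm .
\]
The imaginary part of this identity reads
\begin{multline*}
 \omega\big(T_{q'}(z,w)a,b\big)-\omega\big(a,T_q(w,z)b\big)\\
 =-\int\omega\big(T_{q'}(\zeta,w)a,\,T_q(\zeta,z)b\big)\,(q'-q)(\zeta)\,dm(\zeta).
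\end{multline*}
The choice $q'=q$ gives the first assertion. Using it to move $T_q(w,z)$ and
$T_q(\zeta,z)$ into the first argument of $\omega$, we obtain
\eqref{eq:resolvent}.
\end{proof}

The following lemma is the heart of the paper.

\begin{lemma}\label{lem:key}
Let $q$ be a weight and let $z_1,\dots,z_n$ be distinct points of $\C$. The
real-linear operator $\mathcal T$ on $\C^n$ given by
\[
 (\mathcal Ta)_k=\sum_{j\ne k}T(z_k,z_j)\,a_j
\]
has no positive eigenvalue.
\end{lemma}

\begin{proof}
Suppose that $\mathcal Ta=\lambda a$ with $\lambda>0$ and $a\ne0$. Discarding the
points for which $a_k=0$, we may assume that every $a_k$ is nonzero. Let $u_k$
solve \eqref{eq:u} with pole $z_k$ and residue $a_k$, and put
\[
 u=\sum_ku_k,\qquad \eta=u^2-\sum_ku_k^2=2\sum_{j<k}u_ju_k
\]
on $W=\C\setminus\{z_1,\dots,z_n\}$. The eigenvalue equation says that
$\sum_{j\ne k}u_j(z_k)=\lambda\bar a_k$. Hence, by \eqref{eq:pole},
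\begin{equation}\label{eq:eta}
 \eta(z)=\frac{2\lambda|a_k|^2}{z-z_k}+O\Big(\log\frac1{|z-z_k|}\Big)
 \qquad(z\to z_k).
\end{equation}
On $W$ the derivative $\db\eta$ is real, and the triangle inequality
$|u^2|\le|\eta|+\sum_k|u_k|^2$ gives
\begin{equation}\label{eq:deta}
 \db\eta=-2q\Big(|u|^2-\sum_k|u_k|^2\Big)\ge-2q\,|\eta| .
\end{equation}

Since $\db\eta$ is real, the form $\Re(\eta\,dz)$ is closed on $W$. Its period
around each $z_k$ vanishes, because the residue in \eqref{eq:eta} is real. So
there is a smooth real function $h$ on $W$ with $dh=\Re(\eta\,dz)$. We have
$|\nabla h|=|\eta|$ and $\Delta h=2\db\eta$, and \eqref{eq:deta} becomes
\[
 \Delta h+4q\,|\nabla h|\ge0 .
\]
In other words, $\Delta h+V\cdot\nabla h\ge0$ for the bounded vector field
$V=4q\nabla h/|\nabla h|$, taken to be zero where $\nabla h=0$. By Hopf's strong
maximum principle \cite[Theorem 3.5]{gt}, such a function is constant if it
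attains its maximum on the connected open set $W$.

Integration of \eqref{eq:eta} gives $h(z)=2\lambda|a_k|^2\log|z-z_k|+O(1)$, so
$h\to-\infty$ at every $z_k$. Near infinity $\eta$ is holomorphic and
$O(|z|^{-2})$, so $h$ extends harmonically across $\infty$. Consequently $h$
attains its maximum on $W\cup\{\infty\}$. If it does so at $\infty$, it is constant
near that point. In any case the maximum is attained in $W$. Thus $h$ is
constant, which contradicts its behavior at the points $z_k$.
\end{proof}

\begin{lemma}\label{lem:three}
For every weight and all distinct points $z_1,z_2,z_3\in\C$,
\[
 D(z_1,z_2)\ge0\qquad\text{and}\qquad
 \tr\big(T(z_1,z_2)\,T(z_2,z_3)\,T(z_3,z_1)\big)\le0 .
\]
\end{lemma}

\begin{proof}
Write $T_{jk}=T(z_j,z_k)$ and $D_{jk}=D(z_j,z_k)$. By Lemma~\ref{lem:resolvent},
$D_{jk}=D_{kj}$ and $T_{jk}T_{kj}=-D_{jk}I$. The operator $\mathcal T$ of
Lemma~\ref{lem:key} has zero diagonal blocks, so $\tr\mathcal T=0$.

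For two points, $\mathcal T^2=-D_{12}I$. If $D_{12}<0$, all eigenvalues of
$\mathcal T$ are real and nonzero. As their sum is zero, one of them is positive,
contrary to Lemma~\ref{lem:key}. This proves the first inequality.

For three points, let $\tau$ be the trace in the statement and put
$\sigma=D_{12}+D_{23}+D_{13}\ge0$. Multiplying blocks, we find
\begin{align*}
 (\mathcal T^3)_{11}&=T_{12}T_{23}T_{31}+(T_{12}T_{23}T_{31})^\#=\tau I,\\
 (\mathcal T^3)_{12}&=T_{12}T_{21}T_{12}+T_{12}T_{23}T_{32}+T_{13}T_{31}T_{12}
 =-\sigma T_{12},
\end{align*}
and likewise for the other blocks. Thus
$\mathcal T^3+\sigma\mathcal T-\tau I=0$. Suppose that $\tau>0$. The polynomial
$\lambda^3+\sigma\lambda-\tau$ then has exactly one real root $\lambda_0$, which
is positive, and its other two roots have real part $-\lambda_0/2$. Since
$\tr\mathcal T=0$, the number $\lambda_0$ must be an eigenvalue of $\mathcal T$.
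This again contradicts Lemma~\ref{lem:key}.
\end{proof}

\begin{rem}
If $q$ is small and supported far from the three points, then $L(z,w)$ is close to
$1/(z-w)$ and $S$ is nearly constant. The leading term of $-\tau$ is then $S$
times the square of the Menger curvature of $z_1,z_2,z_3$, by Melnikov's identity
\cite{mel}. Lemma~\ref{lem:three} may thus be seen as a nonlinear form of the
positivity discovered by Melnikov. This remark is not used below.
\end{rem}

\section{The capacity inequality}

The three-point inequality says exactly that $D_q$ decreases as the weight grows.

\begin{lemma}\label{lem:mono}
If $q\le q'$ are weights, then $D_{q'}(z,w)\le D_q(z,w)$ for all $z\ne w$.
\end{lemma}

\begin{proof}
Put $p=q'-q$, and let $T_t$, $D_t$ correspond to $q+tp$ for $0\le t\le1$. The
function $T_t(z,\cdot)=T_t(\cdot,z)^\#$ lies in $L^{3/2}_{\rm loc}$. By
Lemma~\ref{lem:exist}, $T_{t'}(\cdot,w)-T_t(\cdot,w)\to0$ in $L^3_{\rm loc}$ as
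$t'\to t$. So \eqref{eq:resolvent} and H\"older's inequality give
\[
 \frac d{dt}T_t(z,w)=-\int T_t(z,\zeta)\,T_t(\zeta,w)\,p(\zeta)\,dm(\zeta).
\]
Since $(\det M)'=\tr(M'M^\#)$, we obtain
\[
 \frac d{dt}D_t(z,w)
 =\int\tr\big(T_t(z,\zeta)\,T_t(\zeta,w)\,T_t(w,z)\big)\,p(\zeta)\,dm(\zeta).
\]
This is nonpositive by Lemma~\ref{lem:three}.
\end{proof}

From now on the base point is $0$, and all weights vanish near $0$. We abbreviate
$c(E)=c(E,0)$, $L=L_q(\cdot,0)$ and $S=S_q(\cdot,0)$. Comparing the coefficients
of $a$ and $\bar a$ in \eqref{eq:u}, we get
\[
 L=\frac1z-\Ca(q\bar S),\qquad S=-\Ca(q\bar L).
\]
Hence $L-1/z$ and $S$ are holomorphic off $\supp q$ and vanish at infinity. Away
from $0$,
\[
 \db L=-q\bar S,\qquad \db S=-q\bar L .
\]
We define the \emph{capacity of the weight} $q$ to be $s(q)=S(0)$. Formula
\eqref{eq:res} for $LS$ shows that
\begin{equation}\label{eq:energy}
 s(q)=\int q\,\big(|L|^2+|S|^2\big)\,dm\ge0 .
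\end{equation}

\begin{lemma}\label{lem:submod}
If $p,q,q'$ are weights vanishing near $0$ and $q\le q'$, then
\[
 s(q'+p)+s(q)\le s(q')+s(q+p).
\]
\end{lemma}

\begin{proof}
Let $(L_0,S_0)$ and $(L_1,S_1)$ correspond to two weights $q_0$ and $q_1$. The
function $S_1L_0-L_1S_0$ has residue $s(q_1)-s(q_0)$ at $0$. Applying
\eqref{eq:res} and taking real parts, we obtain
\[
 s(q_1)-s(q_0)=\int(q_1-q_0)\,\Re\big(L_0\overline{L_1}-S_0\overline{S_1}\big)\,dm .
\]
Together with the continuity statement in Lemma~\ref{lem:exist}, this gives
\[
 \frac d{dt}\,s(q+tp)=\int D_{q+tp}(\zeta,0)\,p(\zeta)\,dm(\zeta),
 \qquad 0\le t\le1,
\]
and the same formula holds for $q'$. By Lemma~\ref{lem:mono}, the difference
$s(q'+tp)-s(q+tp)$ is nonincreasing in $t$. Compare its values at $t=1$ and
$t=0$.
\end{proof}

It remains to relate the capacity of weights to that of sets.

\begin{lemma}\label{lem:compare}
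Let $q$ be a weight vanishing near $0$. Then $s(q)\le c(\supp q)$. If $q>0$ on a
compact set $E$, then $c(E)\le\liminf_{t\to\infty}s(tq)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:three}, $|S|\le|L|$. On the component of
$\Ch\setminus\supp q$ containing $0$, the meromorphic function $S/L$ is therefore
holomorphic and bounded by one. Its derivative at $0$ is $s(q)$. Extending it by
zero to the other components proves the first assertion.

For the second, choose $\varphi\in C_c^\infty(\{q>0\})$ with $0\le\varphi\le1$ and
$\varphi=1$ near $E$. There is a constant $M$ with $|\db\varphi|\le Mq$. Let
$f\in\mathcal B(E)$ satisfy $f(0)=0$, and let $L,S$ correspond to the weight $tq$.
The function $(1-\varphi)fL^2$, set equal to zero on $E$, is smooth away from $0$.
It is $O(|z|^{-2})$ at infinity and has at most a simple pole at $0$, with residue
$f'(0)$. By \eqref{eq:res},
\[
 f'(0)=\int\big(2tq\,(1-\varphi)\,fL\bar S+fL^2\,\db\varphi\big)\,dm .
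\]
Using \eqref{eq:energy}, we conclude that
\[
 |f'(0)|\le\int tq\,\big(|L|^2+|S|^2\big)\,dm+M\int q\,|L|^2\,dm
 \le\Big(1+\frac Mt\Big)s(tq).
\]
Take the supremum over $f$ and let $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Pick a point $z_0\in\C\setminus(E\cup F)$. The map $z\mapsto1/(z-z_0)$ turns
$\gamma$ into $c$. So it suffices to prove the inequality for $c$ and for compact
sets $E,F\subset\C\setminus\{0\}$.

Let $E^\varepsilon$ and $F^\varepsilon$ be their closed
$\varepsilon$-neighborhoods, with $\varepsilon$ so small that neither contains
$0$. Choose weights $q_1,q_2\le1$, supported in $E^\varepsilon$ and
$F^\varepsilon$ and equal to $1$ on $E$ and $F$, respectively. Then $q_1q_2=1$ on
$E\cap F$, and $q_1+q_2-q_1q_2=1$ on $E\cup F$. Apply Lemma~\ref{lem:submod} with
$q=tq_1q_2$, $q'=tq_1$ and $p=t(1-q_1)q_2$, and then the first part of
Lemma~\ref{lem:compare}:
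\[
 s\big(t(q_1+q_2-q_1q_2)\big)+s(tq_1q_2)\le s(tq_1)+s(tq_2)
 \le c(E^\varepsilon)+c(F^\varepsilon).
\]
As $t\to\infty$, the second part of Lemma~\ref{lem:compare} yields
\[
 c(E\cup F)+c(E\cap F)\le c(E^\varepsilon)+c(F^\varepsilon).
\]
By Montel's theorem, the right-hand side tends to $c(E)+c(F)$ as
$\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
We use the following theorem of Choquet \cite{choquet}. Let $\gamma$ be a
nonnegative increasing function on the compact subsets of the plane, with
$\gamma(\emptyset)=0$, which is continuous along decreasing sequences and
satisfies the inequality of Theorem~\ref{thm1}. Extend $\gamma$ to open sets by
taking suprema over compact subsets, and put
$\gamma^*(E)=\inf\{\gamma(U):U\supset E,\ U\text{ open}\}$. Then $\gamma^*$
satisfies the same inequality for arbitrary sets and is continuous along
increasing sequences of sets. Moreover, for every Borel set $E$, the number
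$\gamma^*(E)$ is the supremum of $\gamma$ over the compact subsets of $E$.

Analytic capacity meets these hypotheses by Montel's theorem and
Theorem~\ref{thm1}. Hence $\gamma=\gamma^*$ on Borel sets, and all three
assertions follow.
\end{proof}

\end{document}
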